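\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dom}{\mathrm{dom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\PFA}{\mathsf{PFA}}

\title[Graphs with slowly growing chromatic numbers]{On the size and chromatic
number of graphs whose finite subgraphs have slowly growing chromatic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 05C63. Secondary 05C15, 03E05, 03E35.}
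\keywords{Uncountable graphs, chromatic number, club guessing, Taylor's conjecture,
proper forcing}

\begin{document}
\begin{abstract}
	We prove in $\ZFC$ that, for every uncountable $\kappa \leq 2^{\aleph_0}$, there
	are graphs of chromatic number $\kappa$ in which the chromatic numbers of finite
	subgraphs grow as slowly as we wish. The graphs have size $\kappa$, unless
	$\kappa = \aleph_1 < 2^{\aleph_0}$, when they have size $\aleph_2$. They refute
	Taylor's conjecture in $\ZFC$. We also show that neither the range of $\kappa$
	nor the size can be improved in $\ZFC$. In particular, the existence of such
	graphs of size $\aleph_1$ is independent of $\ZFC$, which answers a question of
	Lambie-Hanson.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a graph of infinite chromatic number. By the De Bruijn-Erd\H{o}s theorem
\cite{dbe}, $G$ has finite subgraphs of arbitrarily large chromatic number, and we
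write $f_G(k)$ for the least number of vertices in a subgraph of chromatic number at
least $k$. Erd\H{o}s, Hajnal, and Szemer\'{e}di \cite{ehsz} asked whether $f_G$ can
grow arbitrarily fast when $\chi(G)$ is uncountable. Komj\'{a}th and Shelah
\cite{ks05} forced a positive answer, and Lambie-Hanson then found one in $\ZFC$.

\begin{theorem}[Lambie-Hanson \cite{lh}] \label{lh_theorem}
	Given $f:\bb{N} \rightarrow \bb{N}$, some graph $G$ of size $2^{\aleph_1}$ and
	chromatic number $\aleph_1$ satisfies $f_G(k) \geq f(k)$ for all $k \geq 3$.
\end{theorem}

Two questions are left open in \cite{lh}, one about each of the cardinals in this
statement. In both, $f$ is arbitrary, and $f_G(k) \geq f(k)$ is required only for
large $k$.

\begin{question} \label{size_question}
	Does $\ZFC$ provide such a graph with $|G| = \chi(G) = \aleph_1$?
\end{question}

\begin{question} \label{chi_question}
	Are there such graphs of arbitrarily large chromatic number?
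\end{question}

Examples of size $\aleph_1$ are known to exist in the model of \cite{ks05}, under
$\diamondsuit$ \cite{lh}, and, by work of Lambie-Hanson and Uhrik \cite{lhu}, after
adding a Cohen real to a model of a principle called disjoint type guessing. For the
dichromatic number of directed graphs, Jo\'{o} \cite{joo} obtained examples of size
$2^{\aleph_0}$ in $\ZFC$ and, by forcing, examples of size and dichromatic number
$\kappa$ for all infinite $\kappa \leq 2^{\aleph_0}$.

A related problem is \emph{Taylor's conjecture} (see \cite{ehsh}), which says that,
if $G$ is uncountably chromatic, then there are graphs of arbitrarily large chromatic
number all of whose finite subgraphs embed in $G$. It is shown in \cite{ks05} to be
consistently false.

Our first theorem improves both cardinals in Theorem~\ref{lh_theorem} and refutes
Taylor's conjecture, with no assumption beyond $\ZFC$.

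\begin{THMA}
	Suppose that $f:\bb{N} \rightarrow \bb{N}$ and that $\kappa$ is a cardinal with
	$\aleph_1 \leq \kappa \leq 2^{\aleph_0}$. Then there is a graph $G$ such that
	\begin{enumerate}
		\item $\chi(G) = \kappa$ and $|G| = \max\{\kappa, \min\{\aleph_2, 2^{\aleph_0}\}\}$;
		\item $f_G(k) \geq f(k)$ for all $k \geq 3$;
		\item every graph whose finite subgraphs all embed in $G$ has chromatic
		number at most $2^{\aleph_0}$.
	\end{enumerate}
\end{THMA}

Thus there are always examples with $|G| = \chi(G) = 2^{\aleph_0}$ and examples with
$\chi(G) = \aleph_1$ and $|G| \leq \aleph_2$, and $\CH$ gives examples of size
$\aleph_1$. The second theorem shows that $\aleph_2$ cannot be replaced by $\aleph_1$.
Here $\PFA(\omega_1)$ is the forcing axiom for proper posets of size $\aleph_1$ and
families of $\aleph_1$ dense sets. It is consistent relative to $\ZFC$
\cite[Chapter III]{pif}.

\begin{THMB}
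	There is a computable $F:\bb{N} \rightarrow \bb{N}$ such that, if
	$\PFA(\omega_1)$ holds, then every graph $G$ with $|G| = \chi(G) = \aleph_1$
	satisfies $f_G(k) < F(k)$ for all sufficiently large $k$.
\end{THMB}

So the answer to Question~\ref{size_question} is no. The closest earlier result is
that of Komj\'{a}th and Shelah \cite{ks96}: if $\lambda^{\aleph_0} = \lambda$, then
every graph of size and chromatic number $\lambda^+$ contains all members of one of
countably many classes of finite graphs, built by repeated amalgamation. That theorem
does not cover $\aleph_1$, but we use its amalgamations. Theorem B should also be
compared with the result of \cite{lhu} that a weak form of $\PFA$ refutes disjoint
type guessing.

Finally, Theorem B combines with an argument from \cite{ks05} to show that clause (1)
of Theorem A is the best that $\ZFC$ can prove, with or without $\CH$.

\begin{THMC}
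	Suppose that $\CH$ or $\PFA(\omega_1)$ holds. After adding one Cohen real, there
	is $f:\bb{N} \rightarrow \bb{N}$ such that every uncountably chromatic graph $G$
	with $f_G(k) \geq f(k)$ for all sufficiently large $k$ satisfies
	$\chi(G) \leq 2^{\aleph_0}$ and $|G| \geq \min\{\aleph_2, 2^{\aleph_0}\}$.
\end{THMC}

In particular, Question~\ref{chi_question} consistently has a negative answer. We do
not know whether it has a negative answer in $\ZFC$.

Sections~\ref{graph_section} and~\ref{guessing_section} contain the graph-theoretic
and set-theoretic preliminaries, and Theorem A is proved in Section~\ref{a_section}.
Section~\ref{double_section} studies the finite graphs needed for Theorem B, which is
proved in Section~\ref{b_section}. Theorem C is proved in Section~\ref{c_section},
and the last section lists some open problems.

\subsection{Notation and conventions}

Graphs are simple and undirected, subgraphs need not be induced, and $|G|$ is the
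number of vertices of $G$. If $a$ is a set of ordinals, then $a(i)$ is its
$i^{\mathrm{th}}$ element, counting from $0$, and $a[I] = \{a(i) \mid i \in I\}$. We
write $a < b$ if every element of $a$ is below every element of $b$. The set of
$n$-element subsets of $X$ is $[X]^n$, and the image of $X$ under a function
$\varphi$ is $\varphi''X$. Limit ordinals are nonzero.

\section{Specker graphs and layered graphs} \label{graph_section}

We begin with a version of the Specker graphs of Erd\H{o}s and Hajnal \cite{eh}.

\begin{definition}
	Suppose that $\lambda$ is an infinite cardinal and $L \geq 1$ is a natural
	number. Let $n_L = 2L^2 + L + 1$. For $a, b \in [\lambda]^{n_L}$, write
	$a \rightarrow_L b$ if
	\[
		a(L) < b(0) < a(L+1) < b(1) < \cdots < a(n_L - 1) < b(n_L - L - 1).
	\]
	$H_L(\lambda)$ is the graph on $[\lambda]^{n_L}$ in which $a$ and $b$ are
	adjacent if $a \rightarrow_L b$ or $b \rightarrow_L a$.
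\end{definition}

The next fact goes back to \cite{eh}. We include the short proof.

\begin{proposition} \label{specker_prop}
	$H_L(\lambda)$ has no closed walk of odd length at most $L$.
\end{proposition}

\begin{proof}
	Suppose that $\langle a_0, \ldots, a_\ell \rangle$ is such a walk. Call step $j$
	\emph{forward} if $a_j \rightarrow_L a_{j+1}$ and \emph{backward} otherwise. Say
	there are $p$ forward and $q$ backward steps. After reversing the walk if
	necessary, $p > q$. Let $i_0 = L^2$, and let $i_{j+1}$ be $i_j - L$ at a forward
	step and $i_j + L + 1$ at a backward step. Then $0 \leq i_j < n_L$ for all
	$j \leq \ell$, and $a_j(i_j) < a_{j+1}(i_{j+1})$ for all $j < \ell$. Since
	$a_\ell = a_0$, we get $i_0 < i_\ell$. But $i_\ell - i_0 = q - (p-q)L \leq 0$.
\end{proof}

The finite subgraphs of our graphs will be controlled by the following property.

\begin{definition}
	Suppose that $g:\bb{N} \rightarrow \bb{N}$. A graph $G = (V,E)$ is
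	\emph{$g$-layered} if there is $\rho:V \rightarrow {^\omega}2$ such that, for
	every $k \in \bb{N}$, the map $v \mapsto \rho(v) \restriction k$ is not constant
	on any odd cycle of length at most $g(k)$.
\end{definition}

Subgraphs and disjoint unions of $g$-layered graphs are clearly $g$-layered.

\begin{proposition} \label{layered_prop}
	Suppose that $G$ is $g$-layered.
	\begin{enumerate}
		\item Every subgraph of $G$ with at most $g(k)$ vertices has chromatic
		number at most $2^{k+1}$.
		\item If $g$ is unbounded and every finite subgraph of a graph $H$ embeds
		in $G$, then $\chi(H) \leq 2^{\aleph_0}$.
	\end{enumerate}
\end{proposition}

\begin{proof}
	(1) Split the vertices of the subgraph into $2^k$ classes according to
	$\rho(v) \restriction k$. No class contains an odd cycle, so two colors suffice
	for each class.

	(2) Let $W$ be the vertex set of $H$. For each $k$ and each odd cycle of $H$ of
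	length at most $g(k)$, the requirement that $\rho(v) \restriction k$ not be
	constant on the cycle defines a closed subset of the compact space
	$({^\omega}2)^W$. Finitely many requirements can always be met, because the
	finite subgraphs of $H$ are $g$-layered. Hence a single
	$\rho:W \rightarrow {^\omega}2$ meets them all. As $g$ is unbounded, $\rho$ is
	not constant on any odd cycle. So each fiber of $\rho$ is bipartite, and
	$\chi(H) \leq 2 \cdot 2^{\aleph_0}$.
\end{proof}

\section{Club guessing and patterns} \label{guessing_section}

Throughout this section, $\lambda$ is a regular uncountable cardinal and $n \geq 1$ is
a natural number. An \emph{$n$-block sequence} is a sequence
$\vec{b} = \langle b_0, \ldots, b_n \rangle$ of finite subsets of $\lambda$ such that
$b_0 < b_1 < \cdots < b_n$ and $b_1, \ldots, b_n$ are nonempty.

\begin{definition}
	A family $\mc{X}$ of subsets of $\lambda$ of order type $\omega$ is
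	\emph{guessing} if every club in $\lambda$ includes a member of $\mc{X}$. A
	family $\mc{T}$ of $n$-block sequences is \emph{guessing} if, for every club
	$D \subseteq \lambda$, there is $\vec{b} \in \mc{T}$ with
	$\min(b_1), \ldots, \min(b_n) \in D$.
\end{definition}

The intersection of fewer than $\lambda$ clubs is a club. So, if a guessing family of
either kind is a union of fewer than $\lambda$ subfamilies, then one of them is
guessing. We need the following consequence of Shelah's club guessing theorem.

\begin{theorem}[Shelah \cite{ca}] \label{guessing_theorem}
	If $\lambda \geq \aleph_2$ is regular, then there is a guessing family consisting
	of $\lambda$ subsets of $\lambda$ of order type $\omega$.
\end{theorem}

The two lemmas below are a form of the interlacing argument of \cite{ks96},
\cite{ks05}, and \cite{lh}, arranged so that the two sequences may come from different
families. Call a family $\mc{T}$ of $n$-block sequences \emph{branching} if it is
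nonempty and, whenever $\vec{b} \in \mc{T}$, $1 \leq i \leq n$, and $\eta < \lambda$,
there is $\vec{c} \in \mc{T}$ such that $c_j = b_j$ for all $j < i$ and
$\min(c_i) > \eta$.

\begin{lemma} \label{branching_lemma}
	Every guessing family $\mc{T}$ of $n$-block sequences has a branching subfamily.
\end{lemma}

\begin{proof}
	We define when a sequence $\sigma = \langle b_0, \ldots, b_i \rangle$ of finite
	subsets of $\lambda$ is \emph{good}, by downward recursion on $i \leq n$. For
	$i = n$, this means that $\sigma \in \mc{T}$. For $i < n$, it means that there
	are nonempty sets $b$ with arbitrarily large minimum for which
	$\sigma {^\frown} \langle b \rangle$ is good. If $i < n$ and $\sigma$ is not
	good, let $\eta(\sigma) < \lambda$ bound these minima.

	Let $D$ be a club of ordinals $\delta$ such that $\eta(\sigma) < \delta$ whenever
	$\eta(\sigma)$ is defined and all terms of $\sigma$ are subsets of $\delta$. Take
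	$\vec{b} \in \mc{T}$ with $\min(b_1), \ldots, \min(b_n) \in D$. If
	$\langle b_0, \ldots, b_{i+1} \rangle$ is good, then so is
	$\sigma = \langle b_0, \ldots, b_i \rangle$, since otherwise
	$\min(b_{i+1}) \leq \eta(\sigma) < \min(b_{i+1})$. Thus all nonempty initial
	segments of $\vec{b}$ are good. The members of $\mc{T}$ with this property form a
	branching family, because a good sequence can be extended, through good
	sequences, to a member of $\mc{T}$.
\end{proof}

\begin{definition}
	An \emph{$n$-pattern} is a pair $e = (t, \prec)$, where $0 \leq t < n$ and
	$\prec$ is a linear order of $\{t+1, \ldots, n\} \times 2$ such that
	$(i, \varepsilon) \prec (j, \varepsilon)$ whenever $i < j$. A pair
	$(\vec{b}^0, \vec{b}^1)$ of $n$-block sequences \emph{realizes} $e$ if
	$b^0_i = b^1_i$ for all $i \leq t$ and $b^\varepsilon_i < b^{\varepsilon'}_j$
	whenever $(i, \varepsilon) \prec (j, \varepsilon')$.
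\end{definition}

\begin{lemma} \label{pattern_lemma}
	Suppose that $e = (t, \prec)$ is an $n$-pattern, $\mc{T}^0$ and $\mc{T}^1$ are
	branching families of $n$-block sequences, and some
	$\langle b_0, \ldots, b_t \rangle$ is an initial segment of a member of each.
	Then some pair in $\mc{T}^0 \times \mc{T}^1$ realizes $e$.
\end{lemma}

\begin{proof}
	Let $b^0_i = b^1_i = b_i$ for $i \leq t$, and go through the remaining pairs
	$(i, \varepsilon)$ in the order $\prec$. At $(i, \varepsilon)$, use branching to
	choose $b^\varepsilon_i$ above all sets chosen so far, in such a way that
	$\langle b^\varepsilon_0, \ldots, b^\varepsilon_i \rangle$ is an initial segment
	of a member of $\mc{T}^\varepsilon$.
\end{proof}

\section{Proof of Theorem A} \label{a_section}

As in \cite{lh}, consecutive pieces of the sets in a guessing family will serve as
vertices of Specker graphs. In \cite{lh}, the number of pieces that an edge must
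respect is read off a tree of partial colorings, and this tree accounts for both
cardinals in Theorem~\ref{lh_theorem}. We read it off the first difference of two
reals. First differences are also the basis of Jo\'{o}'s construction for directed
graphs \cite{joo}.

\begin{lemma} \label{construction_lemma}
	Suppose that $\lambda$ is a regular uncountable cardinal, $\mc{X}$ is a guessing
	family of subsets of $\lambda$ of order type $\omega$,
	$\aleph_1 \leq \kappa \leq \min\{\lambda, 2^{\aleph_0}\}$, and
	$g:\bb{N} \rightarrow \bb{N} \setminus \{0\}$. Then there is a $g$-layered graph
	of size $\kappa \cdot |\mc{X}|$ and chromatic number $\kappa$.
\end{lemma}

\begin{proof}
	Fix $R \subseteq {^\omega}2$ of size $\kappa$, and divide $\bb{N}$ into intervals
	$I_0 < I_1 < \cdots$ with $|I_k| = n_{g(k)}$. The vertex set of $G$ is
	$R \times \mc{X}$. Vertices $(r,x)$ and $(r',x')$ are adjacent if $r \neq r'$
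	and, for every $k$ with $r \restriction k = r' \restriction k$, the sets $x[I_k]$
	and $x'[I_k]$ are adjacent in $H_{g(k)}(\lambda)$.

	Let $\rho(r,x) = r$. This is a proper coloring, so $\chi(G) \leq \kappa$. If
	$\rho(v) \restriction k$ is constant on a cycle, then $(r,x) \mapsto x[I_k]$
	sends the cycle to a closed walk of the same length in $H_{g(k)}(\lambda)$. By
	Proposition~\ref{specker_prop}, $G$ is $g$-layered.

	Now let $\mu < \kappa$ and $c:R \times \mc{X} \rightarrow \mu$. We find an edge
	whose ends have the same color. Since $\mu < \lambda$, for each $r \in R$ there
	is $\xi_r < \mu$ such that
	\[
		\mc{X}_r = \{x \in \mc{X} \mid c(r,x) = \xi_r\}
	\]
	is guessing. Since $\mu < |R|$, there are distinct $r_0, r_1 \in R$ with
	$\xi_{r_0} = \xi_{r_1}$. Let $K$ be largest with
	$r_0 \restriction K = r_1 \restriction K$, and let $n = \max(I_K) + 1$. For
	$\varepsilon < 2$, the family
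	\[
		\left\{ \langle \emptyset, \{x(0)\}, \ldots, \{x(n-1)\} \rangle \mid
		x \in \mc{X}_{r_\varepsilon} \right\}
	\]
	is guessing, so it has a branching subfamily by Lemma~\ref{branching_lemma}. By
	Lemma~\ref{pattern_lemma} with $t = 0$, we can find $x_0 \in \mc{X}_{r_0}$ and
	$x_1 \in \mc{X}_{r_1}$ whose first $n$ elements interlace in any prescribed way.
	We prescribe that the sets $x_0[I_k] \cup x_1[I_k]$, for $k \leq K$, come one
	after another, and that $x_0[I_k] \rightarrow_{g(k)} x_1[I_k]$ for each
	$k \leq K$. Then $(r_0, x_0)$ and $(r_1, x_1)$ are adjacent and have the same
	color.
\end{proof}

\begin{proof}[Proof of Theorem A]
	Let $g(k) = \max(\{k+1\} \cup \{f(j) \mid j \leq 2^{k+2}\})$. We first find a
	$g$-layered graph $G$ satisfying clause (1).
	\begin{itemize}
		\item If $\kappa \geq \aleph_2$ is regular, apply
		Lemma~\ref{construction_lemma} with $\lambda = \kappa$ and the family from
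		Theorem~\ref{guessing_theorem}.
		\item If $\kappa$ is singular, take the disjoint union of the graphs just
		obtained for the regular cardinals in $[\aleph_2, \kappa)$.
		\item If $\kappa = \aleph_1 < 2^{\aleph_0}$, apply the lemma with
		$\lambda = \aleph_2$ and the family from Theorem~\ref{guessing_theorem}.
		\item If $\kappa = \aleph_1 = 2^{\aleph_0}$, apply the lemma with
		$\lambda = \aleph_1$ and the family of all subsets of $\omega_1$ of order
		type $\omega$, which has size $\aleph_1$.
	\end{itemize}
	Given $j \geq 3$, choose $k \in \bb{N}$ with $2^{k+1} < j \leq 2^{k+2}$.
	Proposition~\ref{layered_prop}(1) gives $f_G(j) > g(k) \geq f(j)$, which is
	clause (2). Clause (3) follows from Proposition~\ref{layered_prop}(2).
\end{proof}

\begin{remark}
	Lemma~\ref{construction_lemma} also gives examples of size $\aleph_1$ whenever
	there is a club-guessing sequence on $\omega_1$.
\end{remark}

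\begin{remark}
	Komj\'{a}th and Shelah \cite[Theorem 4]{ks05} proved that Taylor's conjecture
	consistently holds for all graphs of chromatic number at least $\aleph_2$. By
	Theorem A, that statement implies $\CH$.
\end{remark}

\section{Configurations and doubles} \label{double_section}

This section takes place in $\ZFC$, and block sequences are taken in
$\lambda = \omega_1$. Fix $n \geq 1$. An \emph{$n$-node} is a pair
$(\alpha, s) \in \omega_1 \times [\omega_1]^n$, and an \emph{$n$-configuration} is a
nonempty finite graph $A$ whose vertices are $n$-nodes. Its \emph{support},
$\supp(A)$, is the union of the sets $\{\alpha\} \cup s$ over its vertices
$(\alpha, s)$. A \emph{pointed} configuration is a pair $(A,v)$, where $v$ is a vertex
of $A$.

Two configurations are \emph{similar} if there is an order-preserving bijection
between their supports that carries the vertices and edges of one onto those of the
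other. For pointed configurations, it must also match the distinguished vertices.
Similarity classes are called \emph{types}. There are only finitely many types with a
given number of vertices.

If $(A,v)$ is pointed and $v = (\alpha, s)$, let $\vec{b}(A,v)$ be the unique
$n$-block sequence whose union is $\supp(A)$ and which satisfies $\min(b_i) = s(i-1)$
for $1 \leq i \leq n$. The following operation is a variant of the one-edge
amalgamation of \cite{ks96}.

\begin{definition}
	Suppose that $(A,v)$ and $(A',v')$ both have type $\tau$ and that
	$(\vec{b}(A,v), \vec{b}(A',v'))$ realizes an $n$-pattern $e$. The configuration
	obtained from $A \cup A'$ by adding the edge $\{v, v'\}$ is an \emph{$e$-double},
	or simply a \emph{double}, of $\tau$.
\end{definition}

Note that $v \neq v'$ here, since the last blocks are disjoint. The pattern $e$ and
the sizes of the blocks determine how the two supports sit inside their union.
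Therefore all $e$-doubles of $\tau$ are similar.

\begin{definition}
	A family $\mc{C}$ of $n$-configurations is \emph{rich} if
	\begin{enumerate}
		\item $\mc{C}$ is nonempty and closed under similarity and nonempty subgraphs;
		\item for every $A \in \mc{C}$ and every vertex $v$ of $A$, some double of
		the type of $(A,v)$ is in $\mc{C}$.
	\end{enumerate}
\end{definition}

The next proof is modeled on the forcing argument of \cite[Theorem 2]{ks96}. A maximal
set of commitments takes the place of the forcing relation.

\begin{lemma} \label{rich_lemma}
	The chromatic numbers of the members of a rich family are unbounded.
\end{lemma}

\begin{proof}
	Suppose that $\mc{C}$ is rich and all of its members are $k$-colorable. A
	\emph{commitment} is a triple $(A,v,i)$, where $A \in \mc{C}$, $v$ is a vertex of
	$A$, and $i < k$. A proper $k$-coloring $c$ of $B \in \mc{C}$ \emph{obeys} a set
	$\Sigma$ of commitments if $c(v) = i$ whenever $(A,v,i) \in \Sigma$ and $A$ is a
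	subgraph of $B$. Call $\Sigma$ \emph{consistent} if every $B \in \mc{C}$ has a
	coloring that obeys it. The empty set is consistent, and only finitely many
	commitments concern any given $B$. By Zorn's lemma, there is a maximal consistent
	set $\Sigma$.

	\begin{claim}
		If $v$ is a vertex of some member of $\mc{C}$, then $(A,v,i) \in \Sigma$ for
		some $A$ and $i$.
	\end{claim}

	\begin{proof}
		For $B \in \mc{C}$ containing $v$, let $P(B)$ be the set of values taken at
		$v$ by the colorings of $B$ that obey $\Sigma$. This set is nonempty. Choose
		$A$ with $|P(A)|$ least, and fix $i \in P(A)$. If $A$ is a subgraph of
		$B \in \mc{C}$, then restricting colorings shows that $P(B) \subseteq P(A)$.
		Hence $P(B) = P(A)$ and $i \in P(B)$. So $\Sigma \cup \{(A,v,i)\}$ is
		consistent, and maximality applies.
	\end{proof}

	$\mc{C}$ contains a one-vertex configuration and is closed under similarity. So,
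	for every set $s$ of $n$ countable limit ordinals, some node $(\alpha, s)$ is a
	vertex of a member of $\mc{C}$. By the claim,
	$\{\vec{b}(A,v) \mid (A,v,i) \in \Sigma\}$ is guessing. As there are only
	countably many types, we can fix $\tau$ and $i$ such that
	\[
		\mc{T} = \{\vec{b}(A,v) \mid (A,v,i) \in \Sigma \text{ and } (A,v)
		\text{ has type } \tau\}
	\]
	is guessing. By richness, there is a pattern $e$ such that the $e$-doubles of
	$\tau$ are in $\mc{C}$. Apply Lemma~\ref{pattern_lemma} with both families equal
	to one branching subfamily of $\mc{T}$. We obtain $(A,v,i), (A',v',i) \in \Sigma$
	such that $A \cup A'$, together with the edge $\{v,v'\}$, is an $e$-double $B$ of
	$\tau$. Then $B \in \mc{C}$, and a coloring of $B$ that obeys $\Sigma$ gives the
	color $i$ to both $v$ and $v'$. This is a contradiction.
\end{proof}

\begin{lemma} \label{bound_lemma}
	There is a computable function $m(n,k)$ such that every rich family of
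	$n$-configurations has a member with at most $m(n,k)$ vertices and chromatic
	number at least $k$.
\end{lemma}

\begin{proof}
	Take a propositional variable for each type of $n$-configuration, saying that the
	configurations of this type are in the family. Richness is expressed by a
	computable list of finite clauses: one of the finitely many one-vertex types is
	present, and, if $A$ is present, then so is each nonempty subgraph of $A$ and,
	for each vertex $v$, one of the finitely many types of doubles of the type of
	$(A,v)$. Add the negation of each variable whose configurations have chromatic
	number at least $k$. By Lemma~\ref{rich_lemma}, the resulting list is
	unsatisfiable. By compactness, some finite part is unsatisfiable, and we can
	search for one. Let $m(n,k)$ be the largest number of vertices of a type
	mentioned in it.
\end{proof}

\section{Proof of Theorem B} \label{b_section}

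If $D \subseteq \omega_1$ is a club containing $0$ and $\xi < \omega_1$, let
$D^-(\xi) = \max(D \cap (\xi + 1))$ and $D^+(\xi) = \min(D \setminus (\xi + 1))$. We
use the forcing axiom only through the following principle.

\begin{definition}
	$(\dagger)$ is the assertion that, for every set $J$ of size $\aleph_1$ and every
	$h:J \times [\omega_1]^{<\omega} \rightarrow [\omega_1]^{<\omega}$, there is a
	club $D \subseteq \omega_1$ containing $0$ with the following property: for each
	$\alpha \in J$, there is a nonempty finite $s \subseteq D \setminus \{0\}$ such
	that $D^-(\xi) \in s \cup \{0\}$ for all $\xi \in h(\alpha, s)$.
\end{definition}

\begin{lemma} \label{pfa_lemma}
	$\PFA(\omega_1)$ implies $(\dagger)$.
\end{lemma}

\begin{proof}
	We use a version of Baumgartner's poset for adding a club with finite conditions
	\cite{baumgartner}. A condition is a finite partial function $p$ from $\omega_1$
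	to $\omega_1$ such that $0 \in \dom(p)$, $\delta \leq p(\delta)$ for all
	$\delta \in \dom(p)$, and the intervals $[\delta, p(\delta)]$ are pairwise
	disjoint. Let $q \leq p$ if $\dom(q) \supseteq \dom(p)$ and
	$q(\delta) \geq p(\delta)$ for all $\delta \in \dom(p)$.

	This poset has size $\aleph_1$. To see that it is proper, let $M$ be a countable
	elementary submodel of a large $H(\theta)$, let $p \in M$ be a condition, and let
	$\gamma = M \cap \omega_1$. If $q \leq p \cup \{(\gamma, \gamma)\}$, then
	$q \restriction \gamma \in M$, and every extension of $q \restriction \gamma$ in
	$M$ is compatible with $q$. Hence $p \cup \{(\gamma, \gamma)\}$ is $M$-generic.

	Let $h$ be given; we may assume that $J = \omega_1$. For $\alpha < \omega_1$, let
	$\mc{D}_\alpha$ be the set of conditions $p$ such that
	$s = \dom(p) \setminus \{0\}$ has an element above $\alpha$ and
	\[
		h(\alpha, s) \cup \{\alpha\} \subseteq
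		\bigcup_{\delta \in \dom(p)} [\delta, p(\delta)].
	\]
	This set is dense: first add a large point to the domain, and then, keeping the
	domain fixed, lengthen the intervals to cover the required finite set.

	Take a filter meeting every $\mc{D}_\alpha$, and let $D$ be the union of the
	domains of its members. Then $D$ is unbounded. If $p$ is in the filter and
	$\xi \in [\delta, p(\delta)]$, then $\delta$ is the largest element of
	$D \cap (\xi + 1)$. Every $\xi < \omega_1$ lies in such an interval, so $D$ is
	closed. A member of the filter in $\mc{D}_\alpha$ provides the set $s$ required
	for $\alpha$.
\end{proof}

\begin{theorem} \label{dagger_theorem}
	Suppose that $(\dagger)$ holds and $G = (\omega_1, E)$ is uncountably chromatic.
	Then there is $n \geq 1$ such that $f_G(k) \leq m(n,k)$ for all $k$.
\end{theorem}

\begin{proof}
	Given a set $X$ of $n$-nodes, say that a configuration $A$ \emph{lies over $X$}
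	if its vertices are in $X$ and $(\alpha, s) \mapsto \alpha$ is a graph
	homomorphism from $A$ to $G$. Let $\mc{C}(X)$ be the family of configurations
	similar to one that lies over $X$. A homomorphic image of $A$ has no more
	vertices than $A$ and has chromatic number at least $\chi(A)$. So, if $\mc{C}(X)$
	is rich for some $n$ and $X$, then Lemma~\ref{bound_lemma} finishes the proof. We
	assume that no $\mc{C}(X)$ is rich and show that $\chi(G) \leq \aleph_0$.

	\begin{claim} \label{witness_claim}
		For each $n \geq 1$, we can assign to every $n$-node $v$ a pointed
		configuration $(A_v, v)$ so that the following holds. If $v = (\alpha, s)$
		and $w = (\beta, s')$ are $n$-nodes, $(A_v, v)$ and $(A_w, w)$ are similar,
		and $(\vec{b}(A_v, v), \vec{b}(A_w, w))$ realizes a pattern, then
		$\{\alpha, \beta\} \notin E$.
	\end{claim}

	\begin{proof}
		We define a decreasing sequence of sets $X_\zeta$, starting with the set of
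		all $n$-nodes and taking intersections at limit stages. Suppose that
		$X_\zeta \neq \emptyset$. Then $\mc{C}(X_\zeta)$ satisfies the first clause
		in the definition of richness, so it fails the second. Thus there is a type
		$\tau_\zeta$ of a pointed configuration lying over $X_\zeta$ such that no
		double of $\tau_\zeta$ lies over $X_\zeta$. Form $X_{\zeta + 1}$ by removing
		every $v \in X_\zeta$ for which some $(A,v)$ of type $\tau_\zeta$ lies over
		$X_\zeta$, and, for each such $v$, let $A_v$ be one such $A$.

		No pointed configuration of type $\tau_\zeta$ lies over $X_{\zeta+1}$, so the
		types $\tau_\zeta$ are pairwise distinct. Hence the sequence reaches the
		empty set, and $A_v$ is defined for every $v$. If $v$ and $w$ are as in the
		claim, then they were removed at the same stage $\zeta$. If
		$\{\alpha, \beta\}$ were in $E$, then $A_v \cup A_w$, together with the edge
		$\{v,w\}$, would be a double of $\tau_\zeta$ lying over $X_\zeta$.
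	\end{proof}

	Apply $(\dagger)$ with $J = \omega_1$ and $h(\alpha, s) = \supp(A_{(\alpha, s)})$
	for $s \neq \emptyset$. We obtain a club $D$ and, for each $\alpha < \omega_1$, a
	set $s_\alpha$. Let $v_\alpha = (\alpha, s_\alpha)$. With $n = |s_\alpha|$, let
	$\delta^\alpha_0 < \cdots < \delta^\alpha_n$ enumerate $s_\alpha \cup \{0\}$, and
	let $\langle b^\alpha_0, \ldots, b^\alpha_n \rangle =
	\vec{b}(A_{v_\alpha}, v_\alpha)$. The choice of $s_\alpha$ ensures that
	\begin{equation} \label{block_equation}
		b^\alpha_i \subseteq [\delta^\alpha_i, D^+(\delta^\alpha_i))
		\quad \text{for all } i \leq n.
	\end{equation}

	We now code these blocks, much as in \cite[Lemma 2]{ks96}. For $\delta \in D$,
	fix pairwise distinct $r_\delta \in {^\omega}2$ and injections
	$\varphi_\delta:D^+(\delta) \rightarrow \omega$. The color of $\alpha$ consists of
	\begin{enumerate}
		\item[(a)] the number $n = |s_\alpha|$ and the type of
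		$(A_{v_\alpha}, v_\alpha)$;
		\item[(b)] the sequence $\langle r_{\delta^\alpha_i} \restriction \ell \mid
		i \leq n \rangle$, where $\ell$ is least such that its terms are pairwise
		distinct;
		\item[(c)] the array $\langle \varphi_{\delta^\alpha_i}{}'' b^\alpha_j \mid
		j \leq i \leq n \rangle$.
	\end{enumerate}
	There are countably many colors. Suppose that $\alpha \neq \beta$ have the same
	color. By (b), $\delta^\alpha_i = \delta^\beta_j$ is possible only when $i = j$.
	Since $\delta^\alpha_0 = \delta^\beta_0 = 0$, there is a largest $t \leq n$ with
	$\delta^\alpha_t = \delta^\beta_t$. By (c), $b^\alpha_j = b^\beta_j$ for all
	$j \leq t$. If $t = n$, then the two supports are equal, so the similarity given
	by (a) is the identity and $\alpha = \beta$. Therefore $t < n$.

	The $2(n-t)$ ordinals $\delta^\alpha_i$ and $\delta^\beta_i$ with $i > t$ are
	distinct elements of $D$. By \eqref{block_equation}, the corresponding blocks lie
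	in pairwise disjoint intervals, so the two block sequences realize a pattern. By
	Claim~\ref{witness_claim}, $\{\alpha, \beta\} \notin E$. The coloring is thus
	proper, contrary to the assumption that $\chi(G)$ is uncountable.
\end{proof}

\begin{proof}[Proof of Theorem B]
	Let $F(k) = 1 + \max\{m(n,k) \mid 1 \leq n \leq k+1\}$, and apply
	Lemma~\ref{pfa_lemma} and Theorem~\ref{dagger_theorem}.
\end{proof}

\section{Cohen reals and optimality} \label{c_section}

We take Cohen forcing to be ${^{<\omega}}\omega$ and write
$d:\bb{N} \rightarrow \bb{N}$ for the generic real. The proof of the first lemma is
due to Komj\'{a}th and Shelah \cite[Lemmas 8 and 9]{ks05}, who applied it to a forcing
of size $\aleph_1$.

\begin{lemma} \label{cohen_lemma}
	In the Cohen extension, every graph $G$ with $\chi(G) > 2^{\aleph_0}$ satisfies
	$f_G(k) < d(k)$ for infinitely many $k$.
\end{lemma}

\begin{proof}
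	We may assume that the vertex set of $G$ is an ordinal $\theta$. Fix a name for
	its edge set. For each condition $p$, let $G_p$ be the ground model graph on
	$\theta$ whose edges are the pairs that $p$ forces to be edges. Then
	$G = \bigcup_{\ell < \omega} G_{d \restriction \ell}$. If each of these graphs
	had finite chromatic number, then the product of their colorings would give
	$\chi(G) \leq 2^{\aleph_0}$. So some $H = G_{d \restriction \ell}$ has infinite
	chromatic number. Now $f_G \leq f_H$, and $f_H$ is in the ground model, so
	$f_H(k) < d(k)$ for infinitely many $k$ by genericity.
\end{proof}

\begin{lemma} \label{preservation_lemma}
	Cohen forcing preserves $(\dagger)$.
\end{lemma}

\begin{proof}
	Let $\dot{h}$ be a name for a function as in $(\dagger)$, with $J = \omega_1$.
	For each $\alpha < \omega_1$, condition $p$, and $s \in [\omega_1]^{<\omega}$,
	choose an extension of $p$ that decides $\dot{h}(\alpha, s)$, and let
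	$h'((\alpha, p), s)$ be the value it decides. Let $D$ witness $(\dagger)$ for
	$h'$ in the ground model. For each $\alpha$, every condition then has an
	extension forcing that some $s$ is as required for $\alpha$, $\dot{h}$, and $D$.
	So $D$ is forced to be a witness for $\dot{h}$.
\end{proof}

\begin{proof}[Proof of Theorem C]
	In the extension, let $f(k) = \max\{d(k), F(k)\}$, and suppose that $G$ is
	uncountably chromatic and $f_G(k) \geq f(k)$ for all large $k$. By
	Lemma~\ref{cohen_lemma}, $\chi(G) \leq 2^{\aleph_0}$. If $\CH$ holds in the
	ground model, then it holds in the extension, and
	$|G| \geq \aleph_1 = 2^{\aleph_0}$. If $\PFA(\omega_1)$ holds in the ground
	model, then $(\dagger)$ holds in the extension by Lemmas~\ref{pfa_lemma}
	and~\ref{preservation_lemma}, and Theorem~\ref{dagger_theorem} gives
	$|G| \geq \aleph_2$.
\end{proof}

\begin{remark}
	It follows that a Cohen real does not always add examples of size $\aleph_1$ for
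	every $f$. So the result of \cite{lhu} mentioned in the introduction does need
	some hypothesis on the ground model.
\end{remark}

\section{Questions}

Theorem C leaves open whether a positive answer to Question~\ref{chi_question} is
consistent. The strongest negative answer allowed by Theorem A would be the following.

\begin{question}
	Does $\ZFC$ prove that there is $F:\bb{N} \rightarrow \bb{N}$ such that every
	graph $G$ with $\chi(G) > 2^{\aleph_0}$ satisfies $f_G(k) < F(k)$ for all
	sufficiently large $k$?
\end{question}

The function in Theorem B comes from a compactness argument, which gives no useful
estimate for it.

\begin{question}
	Can the function $F$ in Theorem B be taken to be primitive recursive?
\end{question}

\end{document}
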